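\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sign}{sign}

\title{The Sharp Threshold $p=4$ for Uniqueness in Local and\\ Mixed Local and Nonlocal Nonlinear Measure Data Problems}
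\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines when a $p$-Laplace type equation with measurable coefficients, with or without a nonlocal term, has only one solution obtained as a limit of approximations (SOLA) for every finite signed measure. The local term satisfies the standard growth and ellipticity conditions and is not assumed to be homogeneous. In the range $1<p<n$ the answer changes at $p=4$. If $p\le4$, the SOLA is always unique, and so is the renormalized solution of the local problem. If $4<p<n$, we construct a variational operator in the same class for which a single Dirac mass has a continuum of SOLA. Uniqueness rests on pointwise estimates for the maximal function and the Riesz potential of the difference of two fluxes. The counterexample rests on a folding construction which makes the linearized equation almost insulating across thin strips. It also shows that the strong comparison principle fails in this class for every $p>4$.
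\end{abstract}

\section{Introduction}\label{section1}

Operators which add a nonlocal diffusion to a local one, such as $-\Delta_p+(-\Delta_p)^s$, now have a well developed regularity theory, see \cite{DM24,GK22}. We study the associated Dirichlet problem with measure data
\begin{equation}\label{eq1}
-\dv\A(x,Du)-\mathcal L_\Phi u=\mu\ \text{ in }\Omega,\qquad u=0\ \text{ in }\R^n\setminus\Omega .
\end{equation}
Here $\Omega\subset\R^n$ is bounded and open, $\mu$ is a finite signed Borel measure on $\Omega$, and $1<p<n$ unless stated otherwise. The Carath\'eodory field $\A(x,z)$ is of class $C^1$ in $z\ne0$, and for some $\Lambda\ge1$,
\begin{equation}\label{growth}
|\A(x,z)||z|+|\partial_z\A(x,z)||z|^2\le\Lambda|z|^p,
\end{equation}
\begin{equation}\label{ellipticity}
\langle\partial_z\A(x,z)\xi,\xi\rangle\ge\Lambda^{-1}|z|^{p-2}|\xi|^2 .
\end{equation}
Writing $[f]=f(x)-f(y)$, we define $-\mathcal L_\Phi$ through the form
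\[
\E(u,\varphi)=\iint_{\R^n\times\R^n}\Phi([u])\,[\varphi]\,K(x,y)\dd x\dd y ,
\]
where $\Phi$ is continuous, $K$ is measurable, $s\in(0,1)$, and
\begin{equation}\label{nonlocal}
\Phi\text{ is nondecreasing},\qquad|\Phi(t)|\le\Lambda|t|^{p-1},\qquad0\le K(x,y)\le\Lambda|x-y|^{-n-sp}.
\end{equation}
The choice $K\equiv0$ is allowed, and we call it the \emph{local problem}.

Nonlinear potential theory replaces the representation formula for the Poisson equation by pointwise bounds. Kilpel\"ainen and Mal\'y \cite{KM92,KM94} estimated solutions of the local equation by the Wolff potential
\[
{\bf W}^\mu_{1,p}(x,R)=\int_0^R\left[\frac{|\mu|(B_r(x))}{r^{n-p}}\right]^{\frac1{p-1}}\frac{\mathrm d r}{r},
\]
and Kuusi and Mingione \cite{KuMi} extended such bounds to oscillations under \eqref{growth}--\eqref{ellipticity}. Nonlocal equations were treated in \cite{KMS}. For the mixed problem, Byun and Song \cite{BS23} proved existence and Wolff potential estimates, and Ma, Xiong and Zhang \cite{MXZ} proved universal potential estimates. For general measures this theory, including its recent second order part \cite{DKM}, is applied to solutions obtained as limits of approximations, which go back to Boccardo and Gallou\"et \cite{BG89}. It leaves a basic question unanswered: does the measure determine the solution, or can the limit depend on the approximation?

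For the local problem this question has a long history. Distributional solutions are not unique even for linear equations, by Serrin's example \cite{Se}, but his solution is not a limit of approximations. Uniqueness in the appropriate class holds for $L^1$ data \cite{B6} and for measures which do not charge sets of zero $p$-capacity \cite{BGO,KX}; see \cite{PV} for entire solutions. For arbitrary measures it is known when $p=2$, by duality, and when $p=n$ \cite{DHM,GIS}, while for $p>n$ every measure belongs to $W^{-1,p'}$. A Dirac mass for the $p$-Laplacian was treated in \cite{KV}. Dal Maso, Murat, Orsina and Prignet \cite{DMOP} introduced renormalized solutions for arbitrary measures. Under strong monotonicity and continuity conditions of the kind implied by \eqref{growth}--\eqref{ellipticity}, they proved that two such solutions coincide under an additional hypothesis, for instance that their difference is bounded. They left the general case open.

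We settle the question for the class \eqref{growth}--\eqref{nonlocal} in the whole range $1<p<n$. For $f\in W^{-1,p'}(\Omega)$, the theory of monotone operators gives a unique \emph{weak solution} with datum $f$, that is, a function $u\in W^{1,p}_0(\Omega)$, extended by zero, such that
\[
\int_\Omega\A(x,Du)\cdot D\varphi\dd x+\E(u,\varphi)=\langle f,\varphi\rangle\qquad\text{for all }\varphi\in W_0^{1,p}(\Omega).
\]

\begin{definition}\label{SOLA}
A sequence $\mu_j\in L^\infty(\Omega)$ \emph{approximates} $\mu$ if $\mu_j\to\mu$ in $\mathcal D'(\Omega)$ and $\limsup_j\|\mu_j\|_{L^1}\le|\mu|(\Omega)$. A function $u$ is a \emph{SOLA} to \eqref{eq1} if, for some such sequence, the weak solutions with data $\mu_j$ converge to $u$ almost everywhere.
\end{definition}

This includes the SOLA of \cite{BS23} with zero exterior values, when $\mu$ is extended by zero. Our first result requires neither regularity of $\A$ in $x$ nor homogeneity in $z$.

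\begin{theorem}\label{Unique}
Let $1<p<n$ and $p\le4$, and assume \eqref{growth}--\eqref{nonlocal}. Then \eqref{eq1} has exactly one SOLA $u$ for every finite signed measure $\mu$. For every sequence approximating $\mu$, the weak solutions $u_j$ satisfy $u_j\to u$ and $Du_j\to Du$ in measure.
\end{theorem}

\begin{corollary}\label{Renorm}
Under the assumptions of Theorem \ref{Unique}, the renormalized solution of the local problem in the sense of \cite{DMOP} is unique.
\end{corollary}

The restriction $p\le4$ is sharp. Above it, even the fundamental solution fails to be unique.

\begin{theorem}\label{Nonunique}
Let $4<p<n$. There is a field $\A=\partial_zF$ on $\R^n\times\R^n$ satisfying \eqref{growth}--\eqref{ellipticity}, with $\Lambda=\Lambda(n,p)$, which has the following property. For every bounded open set $\Omega\ni0$ and all $s,\Phi,K$ as in \eqref{nonlocal}, problem \eqref{eq1} with $\mu=\delta_0$ has a continuum of distinct SOLA.
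\end{theorem}

\begin{remark}
The approximating data in Theorem \ref{Nonunique} are smooth probability densities whose supports shrink to the origin. When $K\equiv0$, the solutions are therefore renormalized solutions, by the stability theorem \cite[Theorem 3.4]{DMOP}. They are all comparable to $|x|^{-(n-p)/(p-1)}$ near the origin, so Wolff potential estimates cannot distinguish them. The field $\A$ is not homogeneous in $z$ and is only measurable in $x$. In particular, the example says nothing about the $p$-Laplacian itself.
\end{remark}

The construction has a second consequence, for which $p<n$ is not needed.

\begin{corollary}\label{SCP}
Let $n\ge2$ and $p>4$. There are a field $\A=\partial_zF$ satisfying \eqref{growth}--\eqref{ellipticity} and two Lipschitz weak solutions $u,v$ of $\dv\A(x,Du)=0$ in $B_1$ such that $u=v$ in $\{x_n\le0\}$ and $u<v$ in $\{x_n>0\}$.
\end{corollary}

Both theorems are reduced to the local problem by the following principle.

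\begin{theorem}\label{Transfer}
Let $1<p<n$ and assume \eqref{growth}--\eqref{nonlocal}. Let $\mu_j,\nu_j\in L^\infty(\Omega)$ be bounded in $L^1(\Omega)$. Suppose that the weak solutions of \eqref{eq1} with these data converge a.e.\ to $u$ and $v$, and that those of the local problem converge a.e.\ to $\bar u$ and $\bar v$. Then $u=v$ if and only if $\bar u=\bar v$.
\end{theorem}

Let us explain where the exponent $4$ comes from. For two SOLA of the local problem, the field $\sigma=\A(x,Du)-\A(x,Dv)$ is divergence free, and $u-v$ solves a linear equation with weight $G^{p-2}$, where $G=|Du|+|Dv|$. A logarithmic estimate of Moser type gives a function $\theta$, close to the sign of $u-v$, for which $\int G^{p-2}|D\theta|^2$ is small on $\{k<|u|\le2k\}$. If $p\le2$, this controls $D\theta$ in $L^p$, and we conclude by a truncation argument in the spirit of \cite{AF,DHM}. If $p>2$, the weight may vanish. We then write $\sigma$ as the divergence of a skew-symmetric matrix, as in the div-curl lemma \cite{Mu}. The telescoping argument of \cite{KM92} and an interpolation of Hedberg type \cite{He} bound this matrix by $k\,\GG_k^{p-2}$, where $\GG_k\ge G$ is a maximal function. The Cauchy--Schwarz inequality then leaves
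\[
\int\GG_k^{2p-4}\,G^{4-p}\dd x,
\]
which is controlled by the energy when $p\le4$.

For $p>4$ the smallness of $G$ is a real obstruction. A tube of flow lines of relative width $1/L$ can be folded so that its length is multiplied by $\lambda\approx L$. The gradient in the tube is divided by $\lambda$, and the resistance across it for the linearized equation is multiplied by $\lambda^{p-3}/L\approx L^{p-4}$. The iterated folding is related to Whitney's example \cite{Wh} and to the bi-Lipschitz parametrization of Grushin planes in \cite{RV}. Building the operator from prescribed solutions is a classical device, see for example \cite{Ma}.

The paper is organized as follows. Section \ref{section2} collects auxiliary and known estimates. Section \ref{section3} compares the mixed and local problems and proves Theorem \ref{Transfer}. Section \ref{section4} contains the pointwise estimates for the flux and the proofs of Theorem \ref{Unique} and Corollary \ref{Renorm}. Theorem \ref{Nonunique} and Corollary \ref{SCP} are proved in Section \ref{section5}.

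\section{Preliminaries}\label{section2}

The letters $C,c$ denote positive constants which may change from line to line, and $X\approx Y$ means $cY\le X\le CY$. We set
\[
T_k(t)=\max\{-k,\min\{k,t\}\},\qquad\eta(t)=\min\{1,(t-1)_+\},
\]
and denote by ${\bf M}$ the uncentered Hardy--Littlewood maximal operator. To a pair of functions $u,v$ we associate
\[
w=u-v,\qquad G=|Du|+|Dv|,\qquad\sigma=\sigma(u,v)=\A(x,Du)-\A(x,Dv),\qquad e=e(u,v)=\sigma\cdot Dw .
\]
It is standard that \eqref{growth}--\eqref{ellipticity} imply
\begin{equation}\label{mono}
e\approx G^{p-2}|Dw|^2,\qquad|\sigma|\le CG^{p-2}|Dw|,
\end{equation}
where such products are read as zero on $\{G=0\}$. Consequently
\begin{equation}\label{basic}
|Dw|^p+|\sigma|^{p'}+|\sigma|G\le Ce^{1/2}G^{p/2}.
\end{equation}

\subsection{Auxiliary results}

Let $\T$ be the set of measurable $u:\R^n\to\R$, vanishing outside $\Omega$, such that for some $C_0$,
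\begin{equation}\label{energy}
T_k(u)\in W_0^{1,p}(\Omega),\qquad\int_\Omega|DT_k(u)|^p\dd x\le C_0k\qquad\text{for all }k>0.
\end{equation}
As usual, $Du$ is defined to be $DT_k(u)$ on $\{|u|<k\}$. Constants below may depend on $C_0$ and $\Omega$. The first two lemmas follow the arguments of \cite{B6}.

\begin{lemma}\label{Tlemma}
Let $u,v\in\T$ and $q=\frac{n(p-1)}{n-p}$. For all $k\ge1$,
\begin{equation}\label{weak}
|\{|u|\ge k\}|\le Ck^{-q},\qquad|\{|Du|>k\}|\le Ck^{-\frac{n(p-1)}{n-1}},
\end{equation}
\begin{equation}\label{T1}
\int_\Omega|T_1(w)|^p\dd x\le Ck^{1-p}+Ck^{1/2}\bigg(\int_{\{|w|<1\}}e\dd x\bigg)^{1/2}.
\end{equation}
In particular, $u=v$ if $\int_{\{|w|<1\}}e\dd x=0$.
\end{lemma}

\begin{proof}
The first bound is Sobolev's inequality for $T_k(u)$. The second follows from $|\{|Du|>k\}|\le Ctk^{-p}+Ct^{-q}$ with $t^{1+q}=k^p$. For \eqref{T1}, apply Poincar\'e's inequality to $T_1(w)\big(1-\eta((|u|+|v|)/k)\big)\in W_0^{1,p}(\Omega)$ and use \eqref{basic} and \eqref{energy}.
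\end{proof}

\begin{lemma}\label{compact}
Let $f_j\in L^\infty(\Omega)$ with $\|f_j\|_{L^1}\le M$, and let $u_j$ be the weak solutions with data $f_j$. Then $u_j$ satisfies \eqref{energy} with $C_0=CM$. Along a subsequence, $u_j\to u\in\T$ and $Du_j\to Du$ a.e., and $\A(x,Du_j)\to\A(x,Du)$ in $L^1(\Omega)$. If $v$ arises in the same way from data $f_j'$, then
\begin{equation}\label{L1}
\int_{\{|u-v|<t\}}e(u,v)\dd x\le t\limsup_{j\to\infty}\|f_j-f_j'\|_{L^1}\qquad\text{for all }t>0.
\end{equation}
\end{lemma}

\begin{proof}
Since $\Phi$ is nondecreasing, any two functions $u,v$ satisfy
\begin{equation}\label{sign}
\big(\Phi([u])-\Phi([v])\big)\,[T_t(u-v)]\ge0 .
\end{equation}
Testing with $T_t(u-v)$, we see that weak solutions with data $f,f'$ satisfy $\int_{\{|u-v|<t\}}e\le t\|f-f'\|_{L^1}$. The case $f'=0$ gives \eqref{energy}. By Rellich's theorem and \eqref{weak}, a subsequence converges a.e.\ to some $u\in\T$, and the truncations converge weakly in $W_0^{1,p}$.

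By \eqref{mono}, the set where $|Du_i-Du_j|>\eps$, $|Du_i|+|Du_j|\le k$ and $|u_i-u_j|<t$ has measure at most $C(\eps,k)Mt$. Together with \eqref{weak}, this shows that $(Du_j)$ is Cauchy in measure. The weak convergence of the truncations identifies the limit as $Du$. The second bound in \eqref{weak} makes $|Du_j|^{p-1}$ equi-integrable, which gives the convergence in $L^1$. Fatou's lemma gives \eqref{L1}.
\end{proof}

In particular, SOLA exist, and a SOLA of the local problem is a distributional solution. The next lemma expresses that the nonlocal term has lower order.

\begin{lemma}\label{lower}
There is $\beta=\beta(n,p,s)\in(0,\frac13)$ with the following property. For finitely many $u^i\in\T$ and $k\ge1$, put
\[
V=\sum_i|u^i|,\qquad V^*=\max\{V(x),V(y)\},\qquad Z=\sum_i|[u^i]|,\qquad\rho_k(t)=\max\{k,t^{1-\beta}\}.
\]
Then
\begin{equation}\label{lower-est}
\iint\frac{Z^p}{\rho_k(V^*)}K\dd x\dd y+\iint Z^{p-1}\big|[\eta(V/k)]\big|K\dd x\dd y\le Ck^{-\beta}.
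\end{equation}
\end{lemma}

\begin{proof}
Fix $r\in(p-1,\min\{p,q\})$ and let $3\beta=(1-s)(r-p+1)$. By \eqref{weak}, $\|T_t(u^i)\|_p^p\le Ct^{p-r}$. We apply the interpolation inequality $\iint|[f]|^pK\le C\|f\|_p^{(1-s)p}\|Df\|_p^{sp}$ to $T_t(u^i)$ and obtain
\[
\iint_{\{V^*\le t\}}Z^pK\dd x\dd y\le Ct^{1-3\beta}\qquad(t\ge1).
\]
A dyadic summation gives $\iint Z^p(1+V^*)^{2\beta-1}K\le C$. Since $\rho_k(t)\ge ck^\beta(1+t)^{1-2\beta}$, this bounds the first term in \eqref{lower-est}.

For the second term, note that $|[\eta(V/k)]|\le CZ/\max\{k,V^*\}\le CZ/\rho_k(V^*)$. This is clear if $V^*\le4k$. If $V^*>4k$, the left side vanishes unless $Z\ge V^*/2$.
\end{proof}

\begin{lemma}\label{algebra}
Let $\xi,\zeta\in\R^n$ satisfy $|\xi|=1$, $|\zeta|\le\kappa$ and $\zeta\cdot\xi\ge\kappa^{-1}$. Put
\[
M_{\xi,\zeta}=\frac{\zeta\otimes\zeta}{\zeta\cdot\xi}+I-\xi\otimes\xi,\qquad F_{\xi,\zeta}(z)=\frac1p(\zeta\cdot\xi)^{1-\frac p2}\big(M_{\xi,\zeta}z\cdot z\big)^{\frac p2}.
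\]
Then $M_{\xi,\zeta}\,\xi=\zeta=\partial F_{\xi,\zeta}(\xi)$, and the eigenvalues of $M_{\xi,\zeta}$ lie between positive constants depending only on $n$ and $\kappa$.
\end{lemma}

\begin{proof}
The identities are immediate. The form $M_{\xi,\zeta}z\cdot z$ is nonnegative, and it vanishes only if $z$ is parallel to $\xi$ and orthogonal to $\zeta$, that is, if $z=0$. The admissible pairs $(\xi,\zeta)$ form a compact set.
\end{proof}

\subsection{Estimates for subsolutions and supersolutions}

In this subsection, subsolutions and supersolutions refer to $-\dv\A(x,DU)=0$. The results of \cite{HKM,KM94} are stated for fields that are homogeneous in $z$, but they apply here for the following reason. Given $U$, let $\mathcal B(x,\cdot)=\partial F_{\xi,\zeta}$ with $\xi=DU/|DU|$ and $\zeta=\A(x,DU)/|DU|^{p-1}$, and let $\mathcal B(x,z)=|z|^{p-2}z$ where $DU=0$. Then $\mathcal B$ belongs to the class of \cite{HKM}, with constants depending only on $n,p,\Lambda$, and it agrees with $\A$ on the gradients of $U$ and of its truncations. In particular, by \cite[Theorem 3.34]{HKM}, a subsolution $U$ in $B_{2r}$ satisfies
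\begin{equation}\label{sup}
\operatorname*{ess\,sup}_{B_r}U_+\le C(n,p,\Lambda,t)\bigg(\fint_{B_{2r}}U_+^t\dd x\bigg)^{1/t}\qquad\text{for every }t>0.
\end{equation}

\begin{lemma}\label{super}
Let $U\ge0$ be finite a.e.\ in an open set $N$, and let $\min\{U,k\}$ be a supersolution in $N$ for all large $k$. Then $U$ has a lower semicontinuous representative with $U(x)=\operatorname*{ess\,lim\,inf}_{y\to x}U(y)$, and $\nu=-\dv\A(x,DU)$ is a nonnegative measure. If $B_{4r}(x)\Subset N$ and $m(r)=\inf_{B_r(x)}U$, then
\begin{equation}\label{wolff}
c\,{\bf W}^\nu_{1,p}(x,r)\le U(x)\le Cm(r)+C\,{\bf W}^\nu_{1,p}(x,2r),
\end{equation}
\begin{equation}\label{telescope}
\bigg(\fint_{B_r(x)}|DU|^{p-1}\dd y\bigg)^{\frac1{p-1}}\le C\,\frac{m(r)-m(2r)}r\le C\fint_{B_{4r}(x)}|D\min\{U,m(r)\}|\dd y .
\end{equation}
\end{lemma}

\begin{proof}
For the first assertions see \cite[Chapter 7]{HKM} and \cite{KM92}. Estimate \eqref{wolff} is \cite[Theorem 1.6]{KM94}.

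Let $Y$ be a positive supersolution in $B_{2r}$ and let $\eps=\eps(n,p)>0$ be small. The Caccioppoli inequality and the weak Harnack inequality \cite[Lemma 3.57 and Theorem 3.59]{HKM} give
\[
\fint_{B_r}|DY|^pY^{-1-\eps}\le Cr^{-p}\big(\inf_{B_r}Y\big)^{p-1-\eps},\qquad\fint_{B_r}Y^{(1+\eps)(p-1)}\le C\big(\inf_{B_r}Y\big)^{(1+\eps)(p-1)}.
\]
By H\"older's inequality, $\fint_{B_r}|DY|^{p-1}\le C(r^{-1}\inf_{B_r}Y)^{p-1}$. Taking $Y=\min\{U,k\}-m(2r)+1/k$ and letting $k\to\infty$, we get the first inequality in \eqref{telescope}.

The function $(m(r)-U)_+$ is a subsolution for $\mathcal B$. It vanishes on $B_r(x)$, and its essential supremum over $B_{2r}(x)$ is $m(r)-m(2r)$. Hence \eqref{sup} with $t=1$ and Poincar\'e's inequality give the second inequality.
\end{proof}

\section{Comparison estimates and applications}\label{section3}

We show that, at high levels, a solution of the mixed problem has almost the same flux as the solution of the local problem with the same datum.

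\subsection{Comparison between $Du$ and $D\bar u$}

\begin{lemma}\label{comparison}
Let $u$ and $\bar u$ be the weak solutions of \eqref{eq1} and of the local problem with the same datum $f\in L^\infty(\Omega)$, where $\|f\|_{L^1}\le M$. Let $V=|u|+|\bar u|$. Then
\begin{equation}\label{comp-est}
\int_{\{V<k\}}|\sigma(u,\bar u)|^{p'}\dd x\le Ck^{1-\beta/2}\qquad\text{for all }k\ge1,
\end{equation}
where $C=C(n,p,s,\Lambda,\Omega,M)$.
\end{lemma}

\begin{proof}
We use the notation $w,G,\sigma,e,V^*,Z$ for the pair $(u,\bar u)$. Subtracting the equations gives
\begin{equation}\label{diff}
\int_\Omega\sigma\cdot D\varphi\dd x+\E(u,\varphi)=0\qquad\text{for all }\varphi\in W_0^{1,p}(\Omega).
\end{equation}
Take $\varphi=T_1(w/\rho_k(V))$. As a function of $(u,\bar u)\in\R^2$, it has gradient at most $C/\rho_k(V)$. It follows that $|[\varphi]|\le CZ/\rho_k(V^*)$. Indeed, if $V^*\le k$ or $Z\le V^*/2$, we integrate along a segment in $\R^2$. In the remaining case $\rho_k(V^*)\le V^*\le2Z$ and $|[\varphi]|\le2$. Thus $|\E(u,\varphi)|\le Ck^{-\beta}$ by Lemma \ref{lower}.

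Put $X=\int_{\{|w|<\rho_k(V)\}}e/\rho_k(V)\dd x$. The quotient $\rho_k'(t)/\rho_k(t)$ is at most $1/t$, and it vanishes for $t^{1-\beta}<k$. By \eqref{diff}, \eqref{basic} and \eqref{energy},
\begin{align*}
X&\le Ck^{-\beta}+C\int_{\{|w|<\rho_k(V),\ V^{1-\beta}>k\}}\frac{e^{1/2}G^{p/2}}{V}\dd x\\
&\le Ck^{-\beta}+CX^{1/2}\bigg(\int_{\{V>k\}}\frac{G^p}{V^{1+\beta}}\dd x\bigg)^{1/2}\le Ck^{-\beta}+CX^{1/2}k^{-\beta/2}.
\end{align*}
Hence $X\le Ck^{-\beta}$. On $\{V<k\}$ we have $|w|<k=\rho_k(V)$, so $\int_{\{V<k\}}e\le Ck^{1-\beta}$. Another use of \eqref{basic} gives \eqref{comp-est}.
\end{proof}

\subsection{Removal of the nonlocal term}

\begin{proof}[Proof of Theorem \ref{Transfer}]
Let $u_j,\bar u_j$ be the mixed and local solutions with datum $\mu_j$. By Lemma \ref{compact} we may assume that their gradients converge a.e. Then \eqref{comp-est} holds for the limits $u,\bar u$.

\emph{Step 1.} We claim that \eqref{diff} holds for the limits whenever $\varphi\in W_0^{1,p}\cap L^\infty$ vanishes a.e.\ on $\{V>l\}$ for some $l\ge1$. Put $V_j=|u_j|+|\bar u_j|$, $\xi_j=1-\eta(V_j/k)$ and $\xi_j^*=\min\{\xi_j(x),\xi_j(y)\}$. We have
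\begin{equation}\label{product}
\big|[\varphi\xi_j]-\xi_j^*[\varphi]\big|\le\|\varphi\|_\infty|[\xi_j]| .
\end{equation}
Test \eqref{diff} for $(u_j,\bar u_j)$ with $\varphi\xi_j$. Since $\|D\xi_j\|_p\le Ck^{-1/p'}$, estimates \eqref{comp-est} and \eqref{lower-est} give
\[
\bigg|\int_\Omega\xi_j\,\sigma(u_j,\bar u_j)\cdot D\varphi\dd x+\iint\xi_j^*\,\Phi([u_j])[\varphi]K\dd x\dd y\bigg|\le C\|\varphi\|_\infty k^{-\frac{\beta}{2p'}} .
\]
For fixed $k$, the sequences $\xi_j\sigma(u_j,\bar u_j)$ and $\xi_j^*\Phi([u_j])$ are bounded in $L^{p'}(\mathrm dx)$ and $L^{p'}(K\dd x\dd y)$, respectively, and converge a.e. They therefore converge weakly, and the inequality passes to the limit in $j$.

We then let $k\to\infty$ by dominated convergence. The function $|\sigma||D\varphi|$ is integrable because $D\varphi=0$ a.e.\ on $\{V>l\}$. The function $Z^{p-1}|[\varphi]|K$ is integrable on $\{V^*\le2l\}$ by H\"older's inequality. On $\{V^*>2l\}$, the condition $[\varphi]\ne0$ forces $Z\ge V^*/2$, and \eqref{lower-est} applies. This proves the claim.

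\emph{Step 2.} Let $W=|u|+|\bar u|+|v|+|\bar v|$, $\xi=1-\eta(W/k)$, and
\[
\tau=\sigma(u,v)-\sigma(\bar u,\bar v)=\sigma(u,\bar u)-\sigma(v,\bar v).
\]
By \eqref{comp-est}, $\int|\tau||D\xi|\dd x\to0$ as $k\to\infty$. By Step 1, applied to both pairs,
\begin{equation}\label{four}
\int_\Omega\tau\cdot D\varphi\dd x+\E(u,\varphi)-\E(v,\varphi)=0
\end{equation}
for $\varphi=\xi\,T_1(u-v)$ and for $\varphi=\xi\,T_1(\bar u-\bar v)$.

If $\bar u=\bar v$, then $\tau=\sigma(u,v)$, and we make the first choice. Using \eqref{sign}, the analogue of \eqref{product}, and Lemma \ref{lower} for the four functions, we find
\[
\int_{\{|u-v|<1\}}\xi\,e(u,v)\dd x\le\int_\Omega|\tau||D\xi|\dd x+Ck^{-\beta}\longrightarrow0 .
\]
Hence $u=v$ by Lemma \ref{Tlemma}. If $u=v$, the nonlocal terms in \eqref{four} cancel and $\tau=-\sigma(\bar u,\bar v)$. The second choice of $\varphi$ gives $\bar u=\bar v$ in the same way.
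\end{proof}

\section{Pointwise estimates of the flux and uniqueness}\label{section4}

Throughout this section, $u$ and $v$ are SOLA of the \emph{local} problem with the same measure $\mu$, obtained from sequences $\mu_j$ and $\nu_j$. By Lemma \ref{compact},
\begin{equation}\label{start}
\sigma\in L^1(\Omega),\qquad\dv\sigma=0\ \text{ in }\mathcal D'(\Omega),\qquad\int_{\{|w|<t\}}e\dd x\le Ct\quad(t>0).
\end{equation}

\subsection{Separation of the positive and negative parts}

Definition \ref{SOLA} implies that $\mu_j^\pm\rightharpoonup\mu^\pm$, with convergence of the total masses. Indeed, any weak-$*$ limits of $\mu_j^+$ and $\mu_j^-$ have difference $\mu$ and combined mass at most $|\mu|(\Omega)$. The same holds for $\nu_j^\pm$.

Given $\eps>0$, choose $\varphi^\pm\in C_c(\Omega;[0,1])$ with disjoint supports and $\int(1-\varphi^\pm)\dd\mu^\pm<\eps$. The sequences $\varphi^+\mu_j^+-\varphi^-\mu_j^-$ and $\varphi^+\nu_j^+-\varphi^-\nu_j^-$ approximate the same measure. Along subsequences they produce SOLA $u^\eps$ and $v^\eps$. By \eqref{L1} and \eqref{T1}, $u^\eps\to u$ and $v^\eps\to v$ in measure as $\eps\to0$. To prove $u=v$, we may therefore assume from now on that
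\begin{equation}\label{separated}
\mu_j^\pm\text{ and }\nu_j^\pm\text{ are supported in fixed disjoint compact sets }S^\pm\subset\Omega .
\end{equation}

Fix $R>0$ such that the open $10R$-neighborhoods $N^\pm$ of $S^\pm$ are disjoint and compactly contained in $\Omega$. Let $O$ be the open $R$-neighborhood of $S^+\cup S^-$. Constants may now depend on these sets, but never on the level $k$.

The approximating solutions $u_j$ are subsolutions in $\Omega\setminus S^+$. By \eqref{sup} and \eqref{weak} they are uniformly bounded from above in $\{R/4<\dist(\cdot,S^+)<R\}$. The maximum principle extends this bound to $\{\dist(\cdot,S^+)>R/2\}$. The same reasoning applies to $-u_j$, with the field $-\A(x,-z)$, and to the approximations of $v$. Thus there is $k_0\ge1$ such that
\[
\pm u\le k_0\quad\text{and}\quad\pm v\le k_0\qquad\text{a.e.\ in }\{\dist(\cdot,S^\pm)>R/2\}.
\]

For $k>k_0$, the functions $T_k(u_j)$ are supersolutions in $N^+$, and by Lemma \ref{compact} so is $T_k(u)$. Hence Lemma \ref{super} applies to $k_0+u$ and $k_0+v$ in $N^+$, both with the measure $\mu^+$. It applies likewise to $k_0-u$ and $k_0-v$ in $N^-$, with the measure $\mu^-$. We use the representatives given by that lemma in $N^\pm$, and representatives bounded by $k_0$ elsewhere. For $k>k_0$, the set
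\[
E_k=\{|u|>k\}
\]
is then open and $E_k\Subset O$. At points of $O$ we combine the upper bound in \eqref{wolff} for $v$, with $r=R$, and the lower bound for $u$, with $r=2R$. The infimum in the upper bound is controlled by \eqref{weak}. This gives $C_1\ge1$ such that
\begin{equation}\label{comparable}
|v|\le C_1(1+|u|)\quad\text{everywhere}.
\end{equation}
Finally, by \eqref{weak} we can fix $k_1>k_0$ such that $E_{k_1}$ contains no ball of radius $R$.

\subsection{The maximal function and the Riesz potential of the flux}

For $k\ge k_1$ define
\[
\GG_k=1+{\bf M}\big(|DT_{3C_1k}(u)|+|DT_{3C_1k}(v)|\big).
\]
By \eqref{energy}, \eqref{comparable} and the maximal theorem,
\begin{equation}\label{Gk}
\int_\Omega\GG_k^p\dd x\le Ck,\qquad G\le\GG_k\ \text{ a.e.\ in }\Omega\setminus E_k .
\end{equation}
Although $\GG_k$ involves only truncations, it controls averages of the whole flux at points outside $E_k$.

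\begin{lemma}\label{pointwise}
Let $k\ge k_1$ and $x\in O\setminus E_k$. Then
\begin{equation}\label{max-flux}
\fint_{B_r(x)}|\sigma|\dd y\le C\inf_{B_r(x)}\GG_k^{p-1}\qquad\text{for }0<r\le2R.
\end{equation}
If $p\ge2$, then also
\begin{equation}\label{riesz-flux}
\int_\Omega\frac{|\sigma(y)|}{|x-y|^{n-1}}\dd y\le Ck\,\GG_k(x)^{p-2}.
\end{equation}
\end{lemma}

\begin{proof}
By symmetry we may assume $x\in N^+$. We have $|\sigma|\le C(|Du|^{p-1}+|Dv|^{p-1})$, and $u(x),v(x)<3C_1k$ by \eqref{comparable}. Apply \eqref{telescope} to $U=k_0+u$ and to $U=k_0+v$. Since $m(r)\le U(x)$, its last term is at most $C\inf_{B_r(x)}\GG_k$. This proves \eqref{max-flux}.

Moreover, $\int_0^{2R}(m(r)-m(2r))\frac{\mathrm dr}r\le U(x)\log2$, so the first inequality in \eqref{telescope} gives
\[
\int_0^{2R}\bigg(\fint_{B_r(x)}|\sigma|\dd y\bigg)^{\frac1{p-1}}\dd r\le Ck .
\]
For $p\ge2$, this and \eqref{max-flux} yield $\int_0^{2R}\fint_{B_r(x)}|\sigma|\dd y\dd r\le Ck\,\GG_k(x)^{p-2}$. The left side of \eqref{riesz-flux} is bounded by a constant multiple of this integral plus $CR^{1-n}\|\sigma\|_{L^1}$. The last term can be absorbed because $k,\GG_k\ge1$.
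\end{proof}

We derive two ways of integrating by parts against $\sigma$.

\begin{lemma}\label{truncation}
For $k\ge k_1$ and $\zeta\in W_0^{1,p}(\Omega)$,
\begin{equation}\label{trunc-est}
\bigg|\int_{\Omega\setminus E_k}\sigma\cdot D\zeta\dd x\bigg|\le Ck^{1/p'}\|D\zeta\|_{L^p(E_k)} .
\end{equation}
In particular, $\int_\Omega\sigma\cdot D\zeta\dd x=0$ if $\zeta$ vanishes on some $E_k$.
\end{lemma}

\begin{proof}
By \eqref{Gk}, $\sigma\in L^{p'}(\Omega\setminus E_k)$, so we may assume $\zeta\in C_c^\infty(\Omega)$. Let $d(x)=\dist(x,\R^n\setminus E_k)\le R$ and
\[
\tilde\zeta(x)=\fint_{B_1}\zeta\big(x+\tfrac12d(x)z\big)\dd z .
\]
This function is Lipschitz, has compact support in $\Omega$, and equals $\zeta$ outside $E_k$. By \eqref{start}, the left side of \eqref{trunc-est} is at most $\int_{E_k}|\sigma||D\tilde\zeta|$.

In $E_k$ we have $|D\tilde\zeta(x)|\le\frac32\fint_{B_{d(x)/2}(x)}|D\zeta|$. If $|y-x|<d(x)/2$, then $y\in E_k$, $d(y)\approx d(x)$ and $|x-y|<d(y)$. Fubini's theorem gives
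\[
\int_{E_k}|\sigma||D\tilde\zeta|\dd x\le C\int_{E_k}|D\zeta(y)|\fint_{B_{d(y)}(y)}|\sigma|\dd x\dd y .
\]
Let $\bar y\in\partial E_k\subset O\setminus E_k$ be a point nearest to $y$. Then $B_{d(y)}(y)\subset B_{2d(y)}(\bar y)$, so the inner average is at most $C\GG_k(y)^{p-1}$ by \eqref{max-flux}. We conclude by H\"older's inequality and \eqref{Gk}.
\end{proof}

From now on we write $\eta_k=\eta(|u|/k)$ and $A_k=\{k<|u|\le2k\}$. Thus $|D\eta_k|\le k^{-1}G\,{\bf 1}_{A_k}$ and $\|D\eta_k\|_p\le Ck^{-1/p'}$.

\begin{lemma}\label{stream}
Let $p\ge2$ and $k\ge k_1$. For $\theta\in W^{1,p}(\Omega)$ with $|\theta|\le1$,
\begin{equation}\label{stream-est}
\bigg|\int_\Omega\theta\,\sigma\cdot D\eta_k\dd x\bigg|\le C\int_{A_k}\GG_{2k}^{p-2}\,G\,|D\theta|\dd x+Ck^{-1/p'} .
\end{equation}
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(\Omega;[0,1])$ equal to $1$ on the $2R$-neighborhood of $O$, and put $f=\chi\sigma$. Let $\Gamma$ be the fundamental solution of the Laplacian, $\Delta\Gamma=\delta_0$. Since $\dv f=\sigma\cdot D\chi$,
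\[
f_i=\sum_l\partial_l\Psi_{il}+b_i,\qquad\text{where}\quad\Psi_{il}=\partial_l\Gamma*f_i-\partial_i\Gamma*f_l,\quad b=D\Gamma*(\sigma\cdot D\chi).
\]
Denote mollification at a scale $t<R$ by a superscript $t$. The matrix $\Psi^t$ is smooth and skew-symmetric, $\eta_k$ has compact support in $O$, and $\theta,\eta_k\in W^{1,2}$. Approximating $\eta_k$ by smooth functions, we get
\[
\int\theta f^t\cdot D\eta_k\dd x=-\sum_{i,l}\int\Psi^t_{il}\,\partial_l\theta\,\partial_i\eta_k\dd x+\int\theta\,b^t\cdot D\eta_k\dd x .
\]
We have $|b^t|\le C$ in $O$. The mollifications of $|x|^{1-n}$ are bounded by $C|x|^{1-n}$, so \eqref{riesz-flux} gives $|\Psi^t|\le Ck\,\GG_{2k}^{p-2}$ on $A_k$. The right side is therefore bounded as in \eqref{stream-est}, uniformly in $t$. On $A_k$ we have $f^t\to\sigma$ a.e.\ and $|f^t|\le C\GG_{2k}^{p-1}\in L^{p'}$ by \eqref{max-flux}. Letting $t\to0$ finishes the proof.
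\end{proof}

\subsection{A logarithmic estimate and the proof of uniqueness}

By \eqref{comparable}, a cutoff in $|u|$ also cuts off $|v|$. The test functions below are therefore Lipschitz functions of suitable truncations of $u$ and $v$, and they belong to $W_0^{1,p}(\Omega)$.

For $0<\eps<\frac12$, put $\ell=\log(1/\eps)$ and
\[
h(t)=\sign(t)\min\Big\{1,\ \frac1\ell\log\Big(1+\frac{|t|}{\eps^2}\Big)\Big\},\qquad\theta=h\Big(\frac{w}{1+|u|}\Big).
\]
Note that $h(t)=\sign t$ for $|t|\ge\eps$.

\begin{lemma}\label{log}
There is a constant $C$ independent of $\eps$ such that
\begin{equation}\label{log-est}
\int_{A_k}G^{p-2}|D\theta|^2\dd x\le\frac{C}{\ell^2k}\qquad\text{for all }k\ge k(\eps).
\end{equation}
\end{lemma}

\begin{proof}
Let $a=\eps^2k\ge1$. Let $\phi=\phi_0(|u|/k)$, where $\phi_0$ is Lipschitz and ${\bf 1}_{[1,2]}\le\phi_0\le{\bf 1}_{[1/2,3]}$. By Lemma \ref{truncation} we may test $\dv\sigma=0$ with $\phi^2T_1(w)/(|w|+a)$. The derivative of $T_1(t)/(|t|+a)$ equals $-(|t|+a)^{-2}$ for $|t|>1$, and is at most $1/a$ for $|t|<1$. By \eqref{basic} and \eqref{Gk},
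\begin{align*}
X:=\int_\Omega\frac{\phi^2e}{(|w|+a)^2}\dd x&\le\frac2a\int_{\{|w|<1,\ |u|\ge k/2\}}e\dd x+\frac Ck\int_\Omega\frac{\phi\,e^{1/2}G^{p/2}}{|w|+a}\dd x\\
&\le\frac{2}{\eps^2k}\int_{\{|w|<1,\ |u|\ge k/2\}}e\dd x+CX^{1/2}k^{-1/2}.
\end{align*}
Here $X$ is finite by \eqref{Gk}. The last integral tends to zero as $k\to\infty$, by \eqref{start}. Hence $X\le C/k$ for $k\ge k(\eps)$. On $A_k$ we have
\[
|D\theta|\le\frac1\ell\bigg(\frac{|Dw|}{|w|+a}+\frac Gk\bigg),
\]
and \eqref{log-est} follows from \eqref{mono} and \eqref{Gk}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Unique}]
Existence follows from Lemma \ref{compact}, and so does the convergence of the whole sequence once uniqueness is known. By Lemma \ref{compact} and Theorem \ref{Transfer}, it suffices to prove uniqueness for the local problem, where we may assume \eqref{separated}.

Fix $\eps$ and let $k$ be large. Testing with $T_1(w)(1-\eta_k)$ gives
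\[
\int_{\{|w|<1\}}(1-\eta_k)\,e\dd x=\int_\Omega T_1(w)\,\sigma\cdot D\eta_k\dd x .
\]
On $A_k\cap\{|w|\ge3\eps k\}$, both $T_1(w)$ and $\theta$ equal $\sign w$. By \eqref{basic}, \eqref{start} and \eqref{Gk},
\[
\int_\Omega|T_1(w)-\theta||\sigma||D\eta_k|\dd x\le\frac Ck\bigg(\int_{\{|w|<3\eps k\}}e\dd x\bigg)^{1/2}\bigg(\int_{A_k}G^p\dd x\bigg)^{1/2}\le C\eps^{1/2}.
\]
Thus
\begin{equation}\label{flux}
\int_{\{|w|<1\}}e\dd x\le C\eps^{1/2}+\limsup_{k\to\infty}|I_k|,\qquad I_k:=\int_\Omega\theta\,\sigma\cdot D\eta_k\dd x .
\end{equation}
We claim that $\limsup_k|I_k|\le C/\ell$.

\emph{The case $1<p\le2$.} By H\"older's inequality and \eqref{log-est},
\[
\int_{A_k}|D\theta|^p\dd x\le\bigg(\int_{A_k}G^{p-2}|D\theta|^2\dd x\bigg)^{\frac p2}\bigg(\int_{A_k}G^p\dd x\bigg)^{1-\frac p2}\le C\ell^{-p}k^{1-p}.
\]
Summing over the levels $2^ik$, we obtain $\|D\theta\|_{L^p(E_k)}\le C\ell^{-1}k^{-1/p'}$. In particular $\zeta=\theta\eta_k$ belongs to $W_0^{1,p}(\Omega)$, as the limit of $\theta\eta_k(1-\eta_l)$ when $l\to\infty$. Lemma \ref{truncation} at level $2k$ gives
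\[
|I_k|\le\int_{A_k}|\sigma||D\theta|\dd x+Ck^{1/p'}\|D\theta\|_{L^p(E_{2k})}\le Ck^{1/p'}\|D\theta\|_{L^p(E_k)}\le\frac C\ell .
\]

\emph{The case $2<p\le4$.} Apply Lemma \ref{stream} to $\theta(1-\eta_{2k})\in W_0^{1,p}(\Omega)$, which equals $\theta$ on $A_k$. By the Cauchy--Schwarz inequality,
\[
|I_k|\le C\bigg(\int_{A_k}G^{p-2}|D\theta|^2\dd x\bigg)^{1/2}\bigg(\int_{A_k}\GG_{2k}^{2p-4}G^{4-p}\dd x\bigg)^{1/2}+Ck^{-1/p'}.
\]
Since $p\le4$ and $G\le\GG_{2k}$ on $A_k$, the second integral is at most $\int_\Omega\GG_{2k}^p\le Ck$. The claim follows from \eqref{log-est}.

Letting $\eps\to0$ in \eqref{flux}, we find $\int_{\{|w|<1\}}e\dd x=0$. Hence $u=v$ by Lemma \ref{Tlemma}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Renorm}]
It suffices to show that a renormalized solution $u$ is a SOLA. Write $\mu=\mu_0+\mu_s^+-\mu_s^-$, where $\mu_0$ does not charge sets of zero $p$-capacity and $\mu_s$ is concentrated on such a set. By \cite[Definition 2.29 and Theorem 2.33]{DMOP}, $u$ is finite quasi everywhere and $T_k(u)$ is the weak solution with datum
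\[
\lambda_k={\bf 1}_{\{|u|<k\}}\mu_0+\alpha_k^+-\alpha_k^-,
\]
where the nonnegative measures $\alpha_k^\pm$ converge narrowly to $\mu_s^\pm$. Thus $\lambda_k\to\mu$ in $\mathcal D'(\Omega)$ and $\limsup_k|\lambda_k|(\Omega)\le|\mu|(\Omega)$.

We have $\langle\lambda_k,\varphi\rangle\le|\lambda_k|(\Omega)\|\varphi\|_\infty$ for bounded $\varphi\in W_0^{1,p}(\Omega)$. By the Hahn--Banach theorem, $\lambda_k$ lies in the $W^{-1,p'}$-closure of the convex set $\{f\in L^\infty(\Omega):\|f\|_{L^1}\le|\lambda_k|(\Omega)\}$. By \eqref{basic}, weak solutions depend continuously on data in $W^{-1,p'}$. For $k\in\mathbb N$ we can therefore choose $\mu_k$ in this set, with weak solution $u_k$, such that
\[
\|\mu_k-\lambda_k\|_{W^{-1,p'}}+\|u_k-T_k(u)\|_{W^{1,p}}\le2^{-k}.
\]
Then $\mu_k$ approximates $\mu$ and $u_k\to u$ a.e.
\end{proof}

\section{Nonuniqueness for $p>4$}\label{section5}

In this section $p>4$. We first work in the plane, with coordinates $(a,b)$ and gradient $\nabla$, and we write $\nabla^\perp f=(f_b,-f_a)$.

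\subsection{Insulating strips}

\begin{lemma}\label{strip}
There are $\lambda>1$ and a finite set $\mathcal X$ of $2\times2$ matrices with positive determinant, depending only on $p$, with the following property. For every compact interval $I$ and every integer $J\ge0$, there are a bi-Lipschitz homeomorphism $\Theta=(t,y)$ of $\R\times I$ onto itself and a step function $g:I\to[\lambda^{-J},1]$, symmetric about the midpoint of $I$, such that
\begin{equation}\label{strip-est}
D\Theta\in\diag\big(g(y),1\big)\,\mathcal X\quad\text{a.e.},\qquad\int_Ig^{3-p}\dd y\ge2^J|I| .
\end{equation}
The map $\Theta$ is the identity on the boundary of the strip and moves points by at most $3|I|$.
\end{lemma}

\begin{proof}
\emph{Step 1: three tiles.} In the square $[-\frac12,\frac12]^2$, consider the three paths which run from the midpoint of the left side to the center, and then to the midpoint of another side. Let $P_1,P_2,P_3$ be the sets of points of the square within $\ell^\infty$-distance $\frac14$ of these paths. Thus $P_1=[-\frac12,\frac12]\times[-\frac14,\frac14]$, and $P_2,P_3$ are L-shaped. Each tile meets the boundary of the square in two segments, its entrance and its exit. Fix orientation preserving piecewise affine homeomorphisms $\phi_i:P_1\to P_i$ which map the left and right sides of $P_1$ affinely onto the entrance and the exit. We take $\phi_1$ to be the identity.

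\emph{Step 2: folding.} Let $m\ge1$ be an integer and $L=8m+1$. Divide the square into $L^2$ equal squares, whose centers lie in $L^{-1}\mathbb Z^2$. Each of the three paths visits $L$ centers. For $r=1,\dots,m$, replace its step from $(-2r,0)/L$ to $(-2r+1,0)/L$ by the detour through $(-2r,m)/L$ and $(-2r+1,m)/L$. Each new path is simple and visits $N=L+2m^2$ centers. Put $\lambda=N/L\ge2m/9$. Since $p-3>1$, we can fix $m$ so large that
\begin{equation}\label{p>4}
\lambda^{p-3}\ge2L .
\end{equation}

The $l$-th small square along the $i$-th path carries a small tile $\Sigma_{il}(P_{\iota(i,l)})$ that follows the path, where $\Sigma_{il}$ is an orientation preserving similarity of ratio $1/L$. Consecutive small tiles meet along the exit of the first and the entrance of the second, and other pairs are disjoint. Their union is a polygonal band in $P_i$. It meets $\partial P_i$ exactly in the central parts, of relative length $1/L$, of the entrance and the exit. The closure of its complement in $P_i$ consists of two polygonal discs.

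Cut $P'=[-\frac12,\frac12]\times[-\frac1{4L},\frac1{4L}]$ into $N$ equal rectangles $P'_1,\dots,P'_N$, from left to right. Let $\alpha_l:P'_l\to P_1$ be the affine bijection with linear part $\diag(N,L)$. The maps $\Sigma_{il}\circ\phi_{\iota(i,l)}\circ\alpha_l$ agree on common sides, so they form a homeomorphism of $P'$ onto the band. They also agree with $\phi_i$ on $P'\cap\partial P_1$. Together with $\phi_i|_{\partial P_1}$, they map the boundaries of the two rectangles forming $\overline{P_1\setminus P'}$ onto the boundaries of the two discs. A piecewise affine homeomorphism between the boundaries of two polygonal discs extends to a piecewise affine homeomorphism of the discs \cite[Chapter 5]{Mo}. Let $\hat\phi_i$ be such an extension to $\overline{P_1\setminus P'}$.

\emph{Step 3: iteration.} Set $\phi_i^0=\phi_i$ and
\[
\phi_i^{J+1}=\hat\phi_i\ \text{ on }P_1\setminus P',\qquad\phi_i^{J+1}=\Sigma_{il}\circ\phi^J_{\iota(i,l)}\circ\alpha_l\ \text{ on }P'_l .
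\]
By induction, $\phi_i^J:P_1\to P_i$ is an orientation preserving piecewise affine homeomorphism which equals $\phi_i$ on $\partial P_1$. Let $j(y)$ be the largest $j\le J$ with $|y|\le L^{-j}/4$. The same induction gives
\[
D\phi_i^J(t,y)=\Xi\,\diag(\lambda^{j(y)},1)\quad\text{a.e.},
\]
where $\Xi$ is a rotation by a multiple of $\pi/2$ times a gradient of one of the six maps $\phi_{i'},\hat\phi_{i'}$. These matrices form a finite set independent of $J$. Let $\mathcal X$ consist of their inverses.

Since $\phi_1^J$ is the identity on $\partial P_1$, it extends to $\R\times[-\frac14,\frac14]$ so as to commute with integer horizontal translations. Let $\Theta$ be the inverse of this extension, and let $g=\lambda^{-j(y)}$. Then $g=\lambda^{-J}$ on a fraction $L^{-J}$ of the interval, so \eqref{p>4} gives \eqref{strip-est}. A similarity transfers the construction to any $I$.
\end{proof}

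\subsection{A solution of the linearized equation in the plane}

In the next lemma, $\psi$ is the stream function of a solution $U$, and $Q$ is the stream function of a solution $w$ of the equation linearized at $U$.

\begin{lemma}\label{planar}
Let $b_0>0$. There are locally Lipschitz functions $U,w$, Lipschitz functions $\psi,Q$, and a measurable function $g$ with values in $(0,1]$, all defined on $\R^2$, with the following properties. The constants depend only on $p$ and $b_0$.
\begin{itemize}
\item[(i)] $U\approx\mathrm e^a$ and $|w|\le CU$. The function $w$ has the sign of $b$, and $w=Q=0$ on $\{b=0\}$.
\item[(ii)] On each half-plane $\{\pm b\ge b_0\}$, the functions $U,w$ depend only on $a$, with $|w|\approx\mathrm e^a$, and $\psi,Q$ depend only on $b$. Moreover, $\psi(b)>\psi(-b)$ and $Q(b)=Q(-b)$ for $b\ge b_0$.
\item[(iii)] Almost everywhere, $|\nabla U|\approx\mathrm e^ag$ and $0<|\nabla w|\le C|\nabla U|$, and
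\begin{gather*}
|\nabla\psi|\le Cg^{p-1},\qquad\nabla^\perp\psi\cdot\nabla U\ge c\,\mathrm e^ag^p,\\
|\nabla Q|\le C\mathrm e^{-a}g^{p-2}|\nabla w|,\qquad\nabla^\perp Q\cdot\nabla w\ge c\,\mathrm e^{-a}g^{p-2}|\nabla w|^2 .
\end{gather*}
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: coordinates.} For $j\ge1$, let $d_j=c_0j^{-2}$ and $y_j=2\sum_{i\ge j}d_i$, with $c_0$ chosen so that $y_1=b_0$. Put
\[
I_j=[y_{j+1},y_{j+1}+d_j],\qquad I_j'=[y_{j+1}+d_j,y_j].
\]
Apply Lemma \ref{strip} to $I_j$ and $-I_j$, with the least $J\ge0$ such that $2^J\ge d_j^{-2}$. Outside these strips, let $\Theta$ be the identity and $g=1$. We obtain a Lipschitz homeomorphism $\Theta=(t,y)$ of $\R^2$, locally bi-Lipschitz off the line $\{b=0\}$. It satisfies $|t-a|\le C$, and $y$ has the sign of $b$. The function $g(y)$ is even, and with $\kappa=4\log_2\lambda$,
\begin{equation}\label{resistance}
R_j:=\int_{I_j}g^{3-p}\dd y\ge d_j^{-1},\qquad g\ge cj^{-\kappa}\ \text{ on }I_j .
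\end{equation}
We regard functions of $(t,y)$ as functions of $(a,b)$ through $\Theta$. By \eqref{strip-est},
\begin{equation}\label{chain}
|\nabla f|\approx g|f_t|+|f_y|,\qquad\nabla^\perp F\cdot\nabla f=(f_tF_y-f_yF_t)\det D\Theta,\qquad\det D\Theta\approx g .
\end{equation}
Set
\[
U=\mathrm e^t,\qquad\psi=\int_0^yg^{p-1},\qquad w=\mathrm e^tH(t,y).
\]
The assertions about $U$ and $\psi$ follow from \eqref{chain}. We shall take $H$ odd and $Q$ even in $y$. With $\tilde H=H+H_t$, the remaining assertions in (iii) follow from \eqref{chain} once we show that
\begin{gather}
0<g|\tilde H|+|H_y|\le Cg,\label{A}\\
g|Q_t|+|Q_y|\le Cg^{p-2}\big(g|\tilde H|+|H_y|\big),\label{B}\\
\tilde HQ_y-H_yQ_t\ge c\big(g^{p-1}\tilde H^2+g^{p-3}H_y^2\big).\label{C}
\end{gather}
By parity it suffices to consider $y>0$.

\emph{Step 2: the function $H$.} Let $H_j(t)=2^{-j}(2+(-1)^j\sin t)$. Then
\[
H_j\approx H_j+H_j'\approx2^{-j},\qquad H_j-H_{j+1}=2^{-j}\big(1+\tfrac32(-1)^j\sin t\big).
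\]
Put $H=H_1$ for $y\ge y_1$, put $H=H_j$ on $I_j'$, and put
\[
H=H_{j+1}+\frac{H_j-H_{j+1}}{R_j}\int_{y_{j+1}}^yg^{3-p}\qquad\text{on }I_j .
\]
Let $\omega(y)=2^{-j}$ on $(y_{j+1},y_j]$ and $\omega(y)=\frac12$ for $y>y_1$. Then $H\approx\tilde H\approx\omega$. We have $H_y=0$ outside the intervals $I_j$, while
\begin{equation}\label{Hy}
g^{p-3}H_y=\frac{H_j-H_{j+1}}{R_j}\qquad\text{on }I_j .
\end{equation}
By \eqref{resistance}, $|H_y|\le C2^{-j}j^{\kappa(p-2)}g\le Cg$ on $I_j$. This proves \eqref{A}.

\emph{Step 3: the function $Q$.} The difference $H_j-H_{j+1}$ changes sign. This allows us to make the net flux across each strip vanish over a period. There is a constant $\kappa'>0$, independent of $j$, such that $(H_j-H_{j+1})_+-\kappa'(H_j-H_{j+1})_-$ has mean zero. Put $q_0=0$ and
\[
q_j(t)=-\frac1{R_j}\int_0^t\big((H_j-H_{j+1})_+-\kappa'(H_j-H_{j+1})_-\big)\qquad(j\ge1).
\]
These functions are periodic, and $|q_j|+|q_j'|\le C2^{-j}d_j$ by \eqref{resistance}. Define $q=0$ for $y\ge y_1$ and $q=q_j(t)$ on $I_j$. On $I_j'$, let $q$ interpolate affinely in $y$ between $q_j$ and $q_{j-1}$. Then $|q_t|+|q_y|\le C_22^{-j}$ on $I_j'$ for some constant $C_2$. Set
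\[
Q=q+2C_2\int_0^y\omega g^{p-1}.
\]
Since $q_y=0$ on $I_j$ and $g=1$ on $I_j'$, we have $Q_y\approx\omega g^{p-1}\approx\tilde Hg^{p-1}$ for a.e.\ $y>0$.

Outside the intervals $I_j$ we have $g=1$, $H_y=0$ and $|Q_t|\le C\tilde H$. On $I_j$, formula \eqref{Hy} shows that $-Q_t$ equals $g^{p-3}H_y$ or $\kappa'g^{p-3}H_y$. In both cases \eqref{B} and \eqref{C} follow.

Finally, $H$ and $Q$ have bounded gradients in $(t,y)$ and tend to zero uniformly as $y\to0$. Their odd and even extensions are therefore Lipschitz. Properties (i) and (ii) are now clear from the construction.
\end{proof}

\subsection{Construction of the operator}

\begin{proof}[Proof of Theorem \ref{Nonunique}]
\emph{Step 1: passage to $\R^n$.} Let $\gamma=\frac{n-p}{p-1}>0$, so that $(1+\gamma)(p-1)=n-1$. For $x=(x',x_n)\ne0$, use the coordinates
\[
a=-\gamma\log|x|,\qquad b=\int_0^{x_n/|x|}(1-r^2)^{\frac{n-3}2}\dd r\in[-b_*,b_*],\qquad\vartheta=\frac{x'}{|x'|}\in\mathbb S^{n-2},
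\]
in which $\mathrm dx=\gamma^{-1}|x|^n\dd a\dd b\dd\vartheta$. Apply Lemma \ref{planar} with $b_0=b_*/2$. We regard $U$ and $w$ as locally Lipschitz functions on $\R^n\setminus\{0\}$, independent of $\vartheta$. Then $U\approx|x|^{-\gamma}$.

For $f\in\{\psi,Q\}$, define the vector field
\[
\J f=\gamma|x|^{-n}\Big(f_b\frac{\partial x}{\partial a}-f_a\frac{\partial x}{\partial b}\Big),\qquad\text{so that}\qquad\J f\cdot D\varphi\dd x=(\varphi_af_b-\varphi_bf_a)\dd a\dd b\dd\vartheta .
\]
On $\{|b|\le b_0\}$ the two coordinate vectors are orthogonal and have length comparable to $|x|$. Elsewhere $f_a=U_b=w_b=0$, so only $\partial x/\partial a=-x/\gamma$ is involved. Hence, almost everywhere,
\[
|\J f|\approx|x|^{1-n}|\nabla f|,\qquad|DU|\approx|x|^{-1}|\nabla U|\approx|x|^{-1-\gamma}g,\qquad|Dw|\approx|x|^{-1}|\nabla w|.
\]
Lemma \ref{planar}(iii) therefore gives
\begin{equation}\label{pairs}
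\begin{gathered}
|\J\psi|\le C|DU|^{p-1},\qquad\J\psi\cdot DU\ge c|DU|^p,\qquad0<|Dw|\le C|DU|,\\
|\J Q|\le C|DU|^{p-2}|Dw|,\qquad\J Q\cdot Dw\ge c|DU|^{p-2}|Dw|^2 .
\end{gathered}
\end{equation}

Since $f_a=0$ near $b=\pm b_*$, mollifying $f$ and integrating by parts shows that $\int\J f\cdot D\varphi\dd x=0$ for $\varphi\in C_c^\infty(\R^n\setminus\{0\})$. As $|\J f|\le C|x|^{1-n}$, a cutoff extends this to all $\varphi\in C_c^\infty(\R^n)$ with $\varphi(0)=0$. Taking a radial $\varphi$ with $\varphi(0)=1$, we conclude that
\[
-\dv\J f=|\mathbb S^{n-2}|\big(f(b_*)-f(-b_*)\big)\delta_0 .
\]
By Lemma \ref{planar}(ii), after multiplying $\psi$ by a positive constant,
\begin{equation}\label{divs}
-\dv\J\psi=\delta_0,\qquad\dv\J Q=0\qquad\text{in }\mathcal D'(\R^n).
\end{equation}

\emph{Step 2: the field $\A$.} Fix a point $x$ where \eqref{pairs} holds. With the notation of Lemma \ref{algebra}, let
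\[
\xi=\frac{DU}{|DU|},\quad\zeta=\frac{\J\psi}{|DU|^{p-1}},\quad\xi'=\frac{Dw}{|Dw|},\quad\zeta'=\frac{\J Q}{|DU|^{p-2}|Dw|},\quad F_0=F_{\xi,\zeta},\quad B=M_{\xi',\zeta'} .
\]
Define
\[
P(z)=F_0(\xi)+\zeta\cdot(z-\xi)+\tfrac12B(z-\xi)\cdot(z-\xi),\qquad F_1(z)=F_0(z)+\chi(|z-\xi|)\big(P(z)-F_0(z)\big).
\]
Here $\chi$ is a smooth function with values in $[0,1]$, equal to $1$ on $[0,r_0]$ and to $0$ on $[\frac12,\infty)$, such that $r|\chi'(r)|+r^2|\chi''(r)|\le\delta$. For any $\delta>0$, a logarithmic cutoff has these properties when $r_0$ is small.

For $r=|z-\xi|\le\frac12$ we have $|P-F_0|\le Cr^2$ and $|\partial(P-F_0)|\le Cr$. Consequently
\[
\big|\partial^2F_1-(1-\chi)\partial^2F_0-\chi B\big|\le C\delta
\]
in this ball, and $F_1=F_0$ outside it. For small $\delta=\delta(n,p)$, the field $\partial F_1$ thus satisfies \eqref{growth}--\eqref{ellipticity} with a constant independent of $x$. The same holds for
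\[
\A(x,z)=\partial_zF(x,z),\qquad F(x,z)=|DU|^pF_1(z/|DU|).
\]
On the remaining null set we put $F=|z|^p$. The formulas are explicit, so $\A$ is measurable in $x$.

Since $|Dw|\le C|DU|$ and $|w|\le CU$, there is $\eps_0>0$ such that for $|\eps|\le\eps_0$ the function $U_\eps=U+\eps w$ satisfies
\begin{equation}\label{family}
U_\eps\approx|x|^{-\gamma},\qquad\A(x,DU_\eps)=\J\psi+\eps\,\J Q .
\end{equation}
By \eqref{divs}, $-\dv\A(x,DU_\eps)=\delta_0$ for all these $\eps$.

\emph{Step 3: the Dirichlet problem.} Fix $|\eps|\le\eps_0$. The function $T_k(U_\eps)$ is constant near the origin, and elsewhere it is the minimum of a solution and a constant. It is therefore a locally Lipschitz supersolution in $\R^n$. The nonnegative measure $\lambda_k=-\dv\A(x,DT_k(U_\eps))$ is supported in $\{U_\eps=k\}$, which shrinks to the origin. Testing with a function equal to $1$ on a large ball shows that $\lambda_k$ has mass $1$.

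For large $k$, let $z_k\in W_0^{1,p}(\Omega)$ be the weak solution of the local problem with datum $\lambda_k$. Let $C_3$ be an upper bound for $U_\eps$ outside a fixed ball $B_r(0)\Subset\Omega$. The weak comparison principle gives
\[
T_k(U_\eps)-C_3\le z_k\le T_k(U_\eps)\qquad\text{in }\Omega .
\]
The mollifications of $\lambda_k$ converge to it in $W^{-1,p'}(\Omega)$. We choose one, $\mu_k$, at a scale below $1/k$, whose local solution differs from $z_k$ by at most $2^{-k}$ in $W_0^{1,p}(\Omega)$. Then $\mu_k$ approximates $\delta_0$.

By Lemma \ref{compact}, along a subsequence the local and mixed solutions with data $\mu_k$ converge a.e.\ to SOLA $\bar u_\eps$ and $u_\eps$, and
\[
U_\eps-C_3\le\bar u_\eps\le U_\eps\qquad\text{a.e.\ in }\Omega .
\]
Since $w\approx|x|^{-\gamma}$ in the cone $\{b\ge b_0\}$, the functions $\bar u_\eps$ are pairwise distinct. By Theorem \ref{Transfer}, so are the functions $u_\eps$.
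\end{proof}

\begin{proof}[Proof of Corollary \ref{SCP}]
Apply Lemma \ref{planar} with $b_0=\frac12$ and $(a,b)=(x_1,x_n)$, and put $\J f=(f_b,0,\dots,0,-f_a)$. Since $\mathrm e^a\approx1$ in $B_1$, the inequalities \eqref{pairs} hold there. Step 2 of the preceding proof gives a field $\A$ with $\A(x,DU+\eps Dw)=\J\psi+\eps\,\J Q$ for $|\eps|\le\eps_0$.

By Lemma \ref{planar}(i), the functions $w_+=w{\bf 1}_{\{x_n>0\}}$ and $Q{\bf 1}_{\{x_n>0\}}$ are Lipschitz in $B_1$. The functions $u=U$ and $v=U+\eps_0w_+$ have the fluxes $\J\psi$ and $\J(\psi+\eps_0Q{\bf 1}_{\{x_n>0\}})$, both of which are divergence free. Finally, $v-u$ vanishes for $x_n\le0$ and is positive for $x_n>0$.
\end{proof}

\end{document}
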